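\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\wid}{\mathbf w}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Sharp uniqueness from zeros at two times]{Sharp uniqueness from zeros at two times and gaussian profiles of Schr\"odinger evolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite energy solution of a Schr\"odinger equation with a real, bounded, uniformly continuous stationary potential is zero if it vanishes on the spheres of radii $\alpha\sqrt j$ at time $0$ and on those of radii $\beta\sqrt j$ at time $T$, with $\alpha\beta<4\pi T$. The result holds in every dimension and requires no decay of the potential. Explicit examples show that the constant is sharp, and that the statement fails for complex time-dependent potentials.
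\end{abstract}

\maketitle

\section{Introduction}

We study how many zeros, at two distinct times, a nontrivial solution can have when the equation is
\begin{equation}\label{eq:main}
 i\partial_tu=Hu,\qquad H=-\Delta+V,
\end{equation}
with $u=u(x,t):\R^n\times[0,T]\to\C$ and $V=V(x):\R^n\to\R$ bounded.

The motivation comes from the theory of \textit{Fourier uniqueness pairs}. Write $\hat f(\xi)=\int e^{-2\pi ix\cdot\xi}f(x)\,dx$. Radchenko and Viazovska \cite{RV} showed that an even Schwartz function on $\R$ is determined by the values of $f$ and $\hat f$ at the points $\sqrt j$, $j=0,1,2,\dots$ Stoller \cite{S} extended this to spheres in $\R^n$, and Ramos and Sousa \cite{RS} considered other powers of the integers. Kulikov, Nazarov and Sodin \cite{KNS} then found that, away from the critical case, only the density of the nodes matters. A model case of their theorem is the following:

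{\it if $f$ is a Schwartz function on $\R$ and $f(\pm a\sqrt j)=\hat f(\pm b\sqrt j)=0$ for all large integers $j$, then $ab<1$ implies $f\equiv0$, while for $ab>1$ there are nontrivial examples.}

Since free waves are given by
\[
 e^{iT\Delta}f(x)=(4\pi iT)^{-\frac n2}e^{\frac{i|x|^2}{4T}}
 \Big(e^{\frac{i|\cdot|^2}{4T}}f\Big)^{\wedge}\Big(\frac{x}{4\pi T}\Big),
\]
this has a dynamical form:

{\it a free Schwartz wave on the line with $u(\pm\alpha\sqrt j,0)=u(\pm\beta\sqrt j,T)=0$ for all large $j$ is zero, provided $\alpha\beta<4\pi T$.}

The Hardy uncertainty principle has a similar dynamical form, in which $e^{|x|^2/\alpha^2}u(0)$ and $e^{|x|^2/\beta^2}u(T)$ belong to $L^2$ and the condition is $\alpha\beta<4T$. That statement is known to survive perturbations, with the same constant. Escauriaza, Kenig, Ponce and Vega \cite{EKPV1,EKPV2} proved it for a class of potentials containing all real bounded $V(x)$, and Cassano and Fanelli \cite{CF} for a class of magnetic fields. Their method uses the logarithmic convexity of weighted $L^2$-norms to improve a gaussian bound repeatedly, until an optimal profile is reached.

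The corresponding problem for zeros was taken up by Kehle and Ramos \cite{KR}. They proved uniqueness for nonlinear equations and for complex potentials, with zero sets of codimension one that are much denser than those above. The closest work we know is the recent preprint of Jensen, Pilod and Ramos \cite{JPR}, on zeros at powers of the integers on the line. In the case of a potential they impose decay of $V$ at infinity, and obtain a range of exponents depending on that decay. To our knowledge, it has remained open whether the sharp condition $\alpha\beta<4\pi T$ gives uniqueness in the presence of a potential. We show that it does, in every dimension and without any decay of $V$.

We begin with two examples, which delimit what can be true.

\begin{theorem}\label{thm:example}
Let $n\geq1$ and $\alpha,\beta,T>0$.
\begin{itemize}
\item[(i)] If $\alpha\beta>4\pi T$, there are $\vartheta\in[0,1)$ and a nonzero free wave $u$, the difference of two gaussians, such that $u(0)$ vanishes on $|x|=\alpha\sqrt j$ and $u(T)$ vanishes on $|x|=\beta\sqrt{j+\vartheta}$, for all integers $j\geq0$.
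\item[(ii)] For arbitrary $\alpha,\beta$, there are a smooth complex potential $V(x,t)$ with $|V|\leq Ce^{-c|x|^2}$, $c>0$, and a nonzero Schwartz solution of $i\partial_tu=-\Delta u+Vu$ on $[0,T]$, such that $u(0)$ vanishes on $|x|=\alpha\sqrt j$ and $u(T)$ on $|x|=\beta\sqrt j$, for all large $j$.
\end{itemize}
\end{theorem}

\begin{remark}
The two gaussians in (i) have the same modulus at times $0$ and $T$. Their profiles correspond to the two roots of the quadratic equation that defines the optimal profile in \cite{EKPV2,CF}. Finite sums of gaussians were used for Fourier non-uniqueness by Radchenko and Stoller \cite{RSt}. The potentials in (ii) obey the sharp Hardy principle, by \cite[Theorem 1]{EKPV2}, so uniqueness from zeros is the more fragile property.
\end{remark}

To state the main result we need one definition. If $f\in H^1(\R^n)$, then for almost every $\omega\in\mathbb S^{n-1}$ (for $\omega=\pm1$, if $n=1$) the function $r\mapsto f(r\omega)$ is locally absolutely continuous on $(0,\infty)$. We write $f\in\cZ_\alpha$ if there is $r_0$ such that, for almost every $\omega$, this function has a zero in each interval
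\[
 [r_1,r_2]\subset[r_0,\infty)\quad\text{with}\quad r_2^2-r_1^2=\alpha^2 .
\]
This holds, for instance, if $f$ has zero trace on the spheres $|x|=\alpha\sqrt{j+\vartheta}$ for all large $j$.

\begin{theorem}\label{thm:main}
Let $n\geq1$ and $V=V_1(x)+V_2(x)$, where $V_1,V_2\in L^\infty(\R^n;\R)$ and
\begin{equation}\label{eq:V}
 V_1\text{ is uniformly continuous},\qquad
 \lim_{r\to\infty}\|V_2\|_{L^\infty(|x|>r)}=0 .
\end{equation}
Let $u\in C([0,T];H^1(\R^n))$ solve \eqref{eq:main}, and assume that
\[
 u(0)\in\cZ_\alpha,\qquad u(T)\in\cZ_\beta,\qquad \alpha\beta<4\pi T .
\]
Then $u\equiv0$.
\end{theorem}

\begin{remark}
By Theorem \ref{thm:example}(i), the constant $4\pi$ cannot be increased in any dimension. For $n=1$ and $V=0$, the interpolation basis of \cite{RV} shows that the conclusion also fails when $\alpha\beta=4\pi T$.
\end{remark}

\begin{remark}
There is no smallness or spectral assumption on $V$. All continuous periodic and almost periodic real potentials are allowed, as well as all bounded measurable real ones that tend to zero, however slowly. The solution need not be smooth, so the argument of \cite{KNS}, which ends by counting the zeros of an entire function, is not available.
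\end{remark}

\begin{remark}
Zeros at the radii $c_1j^{a}$ and $c_2j^{b}$ are covered for all $c_1,c_2,T>0$ when $0<a,b\leq\frac12$ and $a+b<1$. We do not treat pairs in which one exponent exceeds $\frac12$, nor nonlinear equations. Thus Theorem \ref{thm:main} is not meant to contain the results of \cite{KNS,KR,JPR} in those directions.
\end{remark}

Following \cite{EKPV2,CF}, we look at the profile $c(t)$ for which $u(t)$ decays like $e^{-|x|^2/c(t)^2}$, but now also outside $[0,T]$. The guiding picture is this. The profile is convex. Conservation of energy bounds its slope by $(c(0)+c(T))/T$. The zeros force a spread of velocities, hence a \textit{corner} of the profile, at $t=0$ and at $t=T$. If $\alpha\beta<4\pi T$, the two corners are too large for the bound on the slope. The proof runs as follows:
\begin{enumerate}
\item we bound the speed of $u$ by its size at two times (Lemma \ref{lem:speed}), and make the bound exact for gaussian tails by logarithmic convexity and self-improvement (Lemma \ref{lem:improved});
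\item we show that the zeros force decay faster than any power (Section \ref{sec:rapid});
\item we introduce a barrier with two corners, and select scales at which $u$ touches it (Section \ref{sec:barrier});
\item we exclude a contact between the corners by the commutator identity used in \cite{EKPV1,CF}, and at the corners by means of the zeros (Sections \ref{sec:weighted} and \ref{sec:conclusion}).
\end{enumerate}
The use of Wirtinger's inequality to exploit the zeros, and its combination with a convexity argument in step (2), are adapted from \cite{KNS}.

\section{Proof of Theorem \ref{thm:example}}

For $\Im z>0$, consider the free wave
\[
 G_z=(\Im z)^{\frac n4}(t-z)^{-\frac n2}e^{\frac{i|x|^2}{4(t-z)}},\qquad
 |G_z|=(4a_z)^{\frac n4}e^{-a_z|x|^2},\qquad a_z(t)=\frac14\,\Im\frac1{t-z}.
\]
If $(t-z)^{-1}-(t-z')^{-1}=d$ is real at some time $t$, then at that time $G_z/G_{z'}$ is a unimodular constant times $e^{id|x|^2/4}$.

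For (i), let $\omega\in(0,\pi/2)$ satisfy $\cos\omega=4\pi T/(\alpha\beta)$, and set
\[
 w_\pm=\frac\beta\alpha(\pm\cos\omega-i\sin\omega),\qquad z_\pm=\frac T{1+w_\pm}.
\]
Then $z_+^{-1}-z_-^{-1}=8\pi/\alpha^2$ and $(T-z_+)^{-1}-(T-z_-)^{-1}=8\pi/\beta^2$. Hence $G_{z_+}/G_{z_-}$ equals $c_0e^{-2\pi i|x|^2/\alpha^2}$ at $t=0$ and $c_Te^{2\pi i|x|^2/\beta^2}$ at $t=T$, with $|c_0|=|c_T|=1$. We take $u=G_{z_+}-c_0G_{z_-}$ and $e^{2\pi i\vartheta}=c_0/c_T$.

For (ii), let $z_0=i$, $z_1^{-1}=z_0^{-1}+8\pi/\alpha^2$ and $(T-z_2)^{-1}=(T-z_0)^{-1}+8\pi/\beta^2$. Let $G_k$ be unimodular multiples of $G_{z_k}$ with $G_1(0,0)=G_0(0,0)$ and $G_2(0,T)=G_0(0,T)$. Since $\dot a_z=-2a_z\Re(t-z)^{-1}$, there are $c,r_0>0$ and $0<t_0<T/2$ such that
\[
 |G_1/G_0|(x,t)\leq e^{-ct|x|^2},\quad |G_2/G_0|(x,T-t)\leq e^{-ct|x|^2}
 \qquad(|x|\geq r_0,\ 0\leq t\leq t_0).
\]
Choose smooth cutoffs with values in $[0,1]$ as follows. The function $\zeta(t)$ equals $1$ near $0$ and vanishes for $t\geq t_0$. The radial function $\chi_1$ rises from $0$ to $1$ inside a closed shell in $|x|>r_0$ that meets no sphere $|x|=\alpha\sqrt j$. The function $\chi_2$ is chosen likewise for $\beta$. Put
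\[
 u=G_0-\zeta(t)\chi_1G_1-\zeta(T-t)\chi_2G_2 .
\]
The zeros of $u$ are exactly the required spheres outside the shells, at $t=0$ and $t=T$, and $(i\partial_t+\Delta)u$ vanishes near them. So $V=(i\partial_t+\Delta)u/u$ is smooth. For large $|x|$ it is supported where a time cutoff varies, and there the displayed bounds give gaussian decay. \qed

\section{Preliminary lemmata}

From now on $V$ is as in Theorem \ref{thm:main}. By scaling we take $T=1$. Adding a constant to $V$ only changes $u$ by a phase, so we assume $V\geq0$. Set $U(t)=e^{-itH}$, $u(t)=U(t)u_0$ for all $t\in\R$, and $u_1=u(1)$. The \textit{time reflection} $u\mapsto\bar u(x,1-t)$ preserves the equation and exchanges the two times.

We denote by $(\cdot,\cdot)$ and $\|\cdot\|$ the scalar product and norm of $L^2(\R^n)$, and put
\[
 D=-i\nabla,\qquad D_r=\frac x{|x|}\cdot D,\qquad J=x+2D=e^{-i\Delta}xe^{i\Delta}.
\]
The space $\Sigma$ has norm $\|f\|_\Sigma^2=\|f\|^2+\|xf\|^2+\|\nabla f\|^2$. By conservation of energy and $|\frac d{dt}\|xu\||\leq2\|\nabla u\|$, the group $U(t)$ is bounded on $\Sigma$ for bounded $t$.

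\begin{lemma}\label{lem:wirt}
Let $f\in\cZ_\alpha$ and $0<K<4\pi/\alpha^2$. Then $f\in\Sigma$, and there is $r_1$ such that
\[
 \|(2D_r+b|x|)(\chi f)\|\geq K\|x\chi f\|
\]
for all $b\in\R$ and all bounded Lipschitz $\chi$ supported in $|x|\geq r_1$.
\end{lemma}

\begin{proof}
Let $h=e^{ib|x|^2/4}\chi f$, so that the left side is $2\|\partial_rh\|$. On almost every ray, $\{h\neq0\}$ is a union of intervals $(r',r'')$ with $r'\geq r_1$ and $r''-r'\leq\alpha^2/(2r')$. On each of them Wirtinger's inequality gives
\[
 \int|\partial_rh|^2dr\geq(2\pi r'/\alpha^2)^2\int|h|^2dr.
\]
As $r_1\to\infty$, $r''/r'\to1$ uniformly. So we may insert the factor $r^{n-1}$ and replace $r'$ by $r$, with an arbitrarily small loss in the constant. The case $b=0$ shows that $xf\in L^2$.
\end{proof}

The next lemma is the only place where \eqref{eq:V} is used.

\begin{lemma}\label{lem:free}
For every $\eps>0$ and $f\in\Sigma$,
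\begin{equation}\label{eq:virial}
 \big|\,\|xU(1)f\|^2-\|Jf\|^2\big|\leq\eps\|f\|_\Sigma^2+C_\eps\|f\|^2 .
\end{equation}
Moreover, if $b\in C_c^\infty(\R^n;\R)$ and $b(0)=0$, then
\begin{equation}\label{eq:egorov}
 \lim_{R\to\infty}\|U(-1)b(x/R)U(1)-b(J/R)\|_{L^2\to L^2}=0 .
\end{equation}
\end{lemma}

\begin{proof}
Write $V=W_1+W_2+W_3$ with real bounded summands, where $W_1$ is Lipschitz, $W_2$ has compact support and $\|W_3\|_\infty\leq\eps$. For $u=U(t)f$, the virial identity reads
\[
 \frac{d^2}{dt^2}\|xu\|^2=8\|\nabla u\|^2+4\int V\operatorname{div}(x|u|^2)\,dx .
\]
Conservation of energy gives $\|\nabla u\|^2=\|\nabla f\|^2+O(\|f\|^2)$. Integrating by parts in the term with $W_1$, we bound the integral by $C\eps\|f\|_\Sigma^2+C_\eps\|f\|\|f\|_\Sigma$. Two integrations in $t$ give \eqref{eq:virial}.

Let $B(t)=b((x+2(1-t)D)/R)$. The operator in \eqref{eq:egorov} equals
\[
 i\int_0^1U(-t)[V,B(t)]U(t)\,dt .
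\]
By Fourier inversion, $B(t)$ is a superposition, with weight $\hat b(y)$, of modulations composed with translations of length at most $C|y|/R$. Hence
\begin{equation}\label{eq:comm}
 \|[W,B(t)]\|\leq C_b\|\nabla W\|_\infty/R\qquad\text{for Lipschitz }W.
\end{equation}
This disposes of $W_1$, and $W_3$ contributes $O(\eps)$.

By the local smoothing estimate \cite{CS} and Duhamel's formula, $f\mapsto U(t)f$ is bounded from $L^2$ to $L^2([0,1];H^{1/2}_{\rm loc})$. Its time derivative is bounded in $H^{-2}$. By the Aubin--Lions lemma, $\mathcal Kf=W_2U(t)f$ is compact from $L^2$ to $L^2([0,1];L^2)$. On the latter space $B(\cdot)\to0$ strongly, because $b(0)=0$. Therefore $\|B\mathcal K\|\to0$, which disposes of $W_2$.
\end{proof}

We localize in energy by the finite propagation method of Cheeger, Gromov and Taylor \cite{CGT}. For even $F$,
\begin{equation}\label{eq:wave}
 F(\sqrt H)=\int_\R\check F(s)\cos(s\sqrt H)\,ds,\qquad
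 \check F(s)=\frac1{2\pi}\int_\R F(\xi)e^{is\xi}d\xi ,
\end{equation}
and $\cos(s\sqrt H)$ is a contraction which enlarges supports by at most $|s|$. If $\phi$ is real with Lipschitz constant $L$, we get
\begin{equation}\label{eq:fps}
 \|[\phi,\cos(s\sqrt H)]\|\leq4L|s|,\qquad
 \|e^\phi\cos(s\sqrt H)e^{-\phi}\|\leq\sqrt3\,e^{2L|s|}.
\end{equation}
Indeed, each set $\{lL|s|\leq\phi<(l+1)L|s|\}$, $l\in\mathbb Z$, interacts only with itself and its two neighbours.

For $k\geq1$ put
\[
 \eta_k(\xi)=\frac1{\sqrt\pi}\int_{-k}^ke^{-(\xi-\xi')^2}d\xi',\qquad P_k=\eta_k(\sqrt H).
\]
Then $0\leq\eta_k\leq1$. Also $1-\eta_k\leq e^{-(k-|\xi|)^2}$ for $|\xi|\leq k$, and $\eta_k\leq\frac12e^{-(|\xi|-k)^2}$ for $|\xi|\geq k$. Since $|s\check\eta_k(s)|\leq Ce^{-s^2/4}$, we have
\begin{equation}\label{eq:P}
 \|[x,P_k]\|\leq C,\qquad\|\sqrt HP_k\|\leq Ck,\qquad\|HP_k\|\leq Ck^2 .
\end{equation}
For $F=e^{-it\xi^2}\eta_k$ and $|t|\leq2$, a gaussian integral gives $|\check F(s)|\leq C\int_{-k}^ke^{-(s-2t\xi')^2/20}d\xi'$. Thus, if $f$ is supported in $|x|\leq a$ and $d\geq1$,
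\begin{equation}\label{eq:maxvel}
 \|(1+|x|)\one_{|x|>a+2|t|k+d}\,U(t)P_kf\|\leq C(1+a+k)^2e^{-d^2/30}\|f\| .
\end{equation}

In the next lemma $\alpha,\beta$ are arbitrary positive numbers, and no zeros are assumed. We set $v=\alpha+\beta$ and
\[
 \cT(r)=\frac1r\Big(\|x\one_{|x|>\alpha r}u_0\|+\|x\one_{|x|>\beta r}u_1\|\Big).
\]

\begin{lemma}\label{lem:speed}
Let $\kappa>v/2$ and $\eps>0$. There are $c,C,r_0>0$, independent of the solution, such that for $u_0\in\Sigma$ with $\|u_0\|=1$, $r\geq r_0$ and $|t|\leq2$, the three quantities
\[
 \tfrac1r\|(1-P_{\kappa r})u_0\|_\Sigma+\|(1-P_{\kappa r})u_0\|,\quad
 \|\one_{\sqrt H>\kappa r}u_0\|,\quad
 \|\one_{|x|>(\alpha+v|t|+\eps)r}u(t)\|
\]
are at most $C\cT(r)+Ce^{-cr^2}$.
\end{lemma}

\begin{proof}
Let $w=(1-P_{\kappa r})u_0$, fix a small $\delta>0$, and write $\cE$ for any bound of the form $Cr\cT(r)+Ce^{-cr^2}$. Splitting $u_0$ at $|x|=\alpha r$ and using \eqref{eq:P} and \eqref{eq:maxvel}, we get $\|x\one_{|x|>(\alpha+\delta)r}w\|\leq\cE$. The same argument applies to $U(1)w=(1-P_{\kappa r})u_1$. Hence
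\[
 \|xw\|\leq(\alpha+\delta)r\|w\|+\cE,\qquad\|xU(1)w\|\leq(\beta+\delta)r\|w\|+\cE .
\]
Since $2\|\nabla w\|\leq\|xw\|+\|Jw\|$, estimate \eqref{eq:virial} gives
\[
 (2-\delta)\|\nabla w\|\leq(v+C\delta)r\|w\|+C_\delta\|w\|+\cE .
\]
On the other hand, the bound on $1-\eta_{\kappa r}$ gives
\[
 (\kappa-\delta)r\|w\|\leq\|\sqrt Hw\|+\cE\leq\|\nabla w\|+C\|w\|+\cE .
\]
As $2\kappa>v$, for small $\delta$ and large $r$ we obtain $r\|w\|\leq\cE$, and then $\|w\|_\Sigma\leq\cE$. The second quantity is at most $2\|w\|$. For the third, use the first with $\kappa=v/2+\eps/8$, write
\[
 u_0=w+P_{\kappa r}\one_{|x|>\alpha r}u_0+P_{\kappa r}\one_{|x|\leq\alpha r}u_0,
\]
and apply \eqref{eq:maxvel} with $d=\eps r/2$ to the last term.
\end{proof}

The error $e^{-cr^2}$ is too large when $u$ itself has gaussian tails, and we now remove it. Define the \textit{width}
\[
 \wid(f)=\inf\{c>0:e^{|x|^2/c^2}f\in L^2\}.
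\]
The inequality $\wid(f)\leq c$ is equivalent to each of
\[
 \log\|\one_{|x|>r}f\|\leq-(c^{-2}+o(1))r^2,\qquad
 \log\|e^{\mu\cdot x}f\|\leq(c^2/4+o(1))|\mu|^2,
\]
as $r,|\mu|\to\infty$. The next lemma is the main use of logarithmic convexity. The weight in its proof, which vanishes at the initial time of a heat flow, is modelled on \cite{EKPV3}.

\begin{lemma}[improved speed bound]\label{lem:improved}
Let $0\neq u_0\in H^1$, $\wid(u_0)\leq c_0$ and $\wid(u_1)\leq c_1$, with $c_0,c_1>0$. Then $e^{sH}u_0\in L^2$ for $s<4/(c_0+c_1)^2$, and
\[
 \wid(u(t))\leq c_0+(c_0+c_1)|t|\qquad\text{for all }t\in\R .
\]
\end{lemma}

\begin{proof}
Let $h_*=\sup\{s:e^{sH}u_0\in L^2\}$, which is the same for $u_1$. Lemma \ref{lem:speed} with $(\alpha,\beta)=(c_0,c_1)$ shows that $h_*>0$. We use the Davies-type bound (cf.\ \cite{D})
\begin{equation}\label{eq:davies}
 \|e^{\mu\cdot x}e^{-zH}f\|\leq\exp\Big(|z|\|V\|_\infty+\frac{|\mu|^2|z|^2}{\Re z}\Big)\|e^{\mu\cdot x}f\|,\qquad\Re z>0 .
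\end{equation}
It follows from Plancherel's theorem when $V=0$, and then from the Dyson series.

The function $z\mapsto\log\|\one_{|x|>r}e^{-zH}u_0\|$ is subharmonic in $\Re z>-h_*$ and locally bounded above, uniformly in $r$. By \eqref{eq:davies} it is at most $C-cr^2$ on $|z-1|\leq\frac12$. The two-constants theorem gives a bound of the same form on every compact subset. By Cauchy's formula, each $H^je^{-zH}u_0$ therefore has some gaussian decay, locally uniformly in $\Re z>-h_*$. This justifies the following computation.

Fix $0<h<h_*$ and $\lambda\in\R^n$, and let $f(\theta)=e^{\theta\lambda\cdot x}e^{(1-\theta)hH}u_0$ for $0\leq\theta\leq1$. Then $f'=(\cS+\cA)f-hVf$, where
\[
 \cS=\lambda\cdot x+h\Delta+h\theta^2|\lambda|^2,\qquad\cA=-2h\theta\lambda\cdot\nabla,\qquad
 \cS'+[\cS,\cA]=4h\theta|\lambda|^2 .
\]
Here $\cS$ is symmetric and $\cA$ is skew-symmetric. For $\mathcal N=(\cS f,f)/\|f\|^2$, the frequency inequality \cite[Lemma 1]{EKPV2} states that
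\[
 \mathcal N'\geq\frac{((\cS'+[\cS,\cA])f,f)}{\|f\|^2}-\frac{\|f'-\cS f-\cA f\|^2}{2\|f\|^2}\geq4h\theta|\lambda|^2-C.
\]
Moreover $(\log\|f\|)'=\mathcal N+O(1)$. So $\log\|f\|-\frac23h|\lambda|^2\theta^3$ differs from a convex function by an amount bounded independently of $\lambda$, and
\[
 \log\|f(\theta)\|\leq\theta\log\|e^{\lambda\cdot x}u_0\|-\tfrac23h|\lambda|^2\theta(1-\theta^2)+C .
\]
Put $\mu=\theta\lambda$ and $s=(1-\theta)h$, with $0<\theta<1$. Since $\frac23(1+\theta)/\theta\geq1$,
\begin{equation}\label{eq:heat}
 \log\|e^{\mu\cdot x}e^{sH}u_0\|\leq\Big(\frac{c_0^2}{4\theta}-s+o(1)\Big)|\mu|^2 .
\end{equation}
The same holds for $u_1$, with $c_1$.

Suppose that $h_*<\infty$. Fix $\kappa>(c_0+c_1)/2$, and let $c$ be given by Lemma \ref{lem:speed} with $(\alpha,\beta)=(c_0,c_1)$. Choose $0<\theta<\min(c,1)$ and $s=(1-\theta)h_*$. Letting $h\uparrow h_*$ in \eqref{eq:heat} with $s$ fixed, we see that the solution $e^{sH}u(t)$ has widths at most $c_0/\sqrt\theta$ and $c_1/\sqrt\theta$ at times $0$ and $1$. For this solution $\cT(r)\leq e^{-(\theta+o(1))r^2}$. Since $\theta<c$, Lemma \ref{lem:speed} gives
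\[
 \|\one_{\sqrt H>\kappa r}e^{sH}u_0\|\leq e^{-(\theta+o(1))r^2}.
\]
Hence $h_*\geq s+\theta/\kappa^2$, that is, $h_*\geq\kappa^{-2}$. We conclude that $h_*\geq4/(c_0+c_1)^2$.

Finally, $u(t)=e^{-(s+it)H}e^{sH}u_0$. By \eqref{eq:davies} and \eqref{eq:heat},
\[
 \wid(u(t))^2\leq\frac{c_0^2}\theta+\frac{4t^2}{(1-\theta)h}.
\]
The infimum over $\theta$ is $(c_0+2|t|/\sqrt h)^2$. Now let $h\uparrow4/(c_0+c_1)^2$.
\end{proof}

The last lemma is a weighted inequality of Bernstein type.

\begin{lemma}\label{lem:bern}
Let $j\geq2$ be an integer and $W>0$. If $\phi$ is real, bounded and Lipschitz with $|\nabla\phi|\leq W/8$, then for $f\in H^2$
\[
 \|e^\phi Hf\|\leq CW^2(\log j)^3\|e^\phi f\|+e^{\sup\phi}\big\|H\min(1,\sqrt H/W)^{2j}f\big\| .
\]
\end{lemma}

\begin{proof}
Let $F(\xi)=\xi^2(1-\tanh^{2j}\xi)$, so that
\[
 H=W^2F(\sqrt H/W)+H\tanh^{2j}(\sqrt H/W).
\]
The second operator gives the last term. In the strip $|\Im\xi|\leq\pi/4$ we have $|\tanh\xi|\leq1$, hence $|1-\tanh^{2j}\xi|\leq\min(2,Cje^{-2|\Re\xi|})$. A shift of contour gives $|\check F(s)|\leq C(\log j)^3e^{-\pi|s|/4}$. We conclude by \eqref{eq:wave} and \eqref{eq:fps}.
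\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We argue by contradiction and normalize $\|u_0\|=1$. Fix $\sigma$ with
\[
 1<\sigma<\frac{4\pi}{\alpha\beta}.
\]
By Lemma \ref{lem:wirt}, $u_0\in\Sigma$ and, for bounded Lipschitz $\chi$ supported far from the origin,
\begin{equation}\label{eq:W}
 \frac{\sigma\beta}\alpha\|x\chi u_0\|\leq\|(2D_r+|x|)(\chi u_0)\|\leq\|J(\chi u_0)\| .
\end{equation}
The same holds for the time reflection of $u$, with $\alpha$ and $\beta$ exchanged.

\subsection{Rapid decay}\label{sec:rapid}
We first prove that
\begin{equation}\label{eq:rapid}
 \cT(r)=O(r^{-N})\qquad\text{for every }N .
\end{equation}
Choose smooth $\chi,\psi:[0,\infty)\to[0,1]$ with $\chi=0$ on $[0,1]$, $\chi=1$ on $[\sqrt\sigma,\infty)$, $\psi=0$ on $[0,\sqrt\sigma]$, $\psi=1$ near infinity, and
\begin{equation}\label{eq:chipsi}
 y^2-\sigma^2\leq y^2\psi(y)^2\leq\sigma^2(y^2-1)\chi(y)^2 .
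\end{equation}
For instance, cut off $\sqrt{1-y^{-2}}$ between $\sqrt\sigma$ and $\sigma$, and raise it to $1$ for large $y$. For large $R$ put
\[
 \chi_R(x)=\chi\Big(\frac{|x|}{\alpha R}\Big),\qquad
 \Psi(x)=\frac x\beta\,\psi\Big(\frac{|x|}{\beta R}\Big),\qquad
 r=\frac{\min(\alpha,\beta)}{3v+1}R .
\]
Split $u_0=\ell+f$, with $\ell=P_{vr}\one_{|x|\leq\alpha r}u_0$. By Lemma \ref{lem:speed} and \eqref{eq:P},
\[
 \|f\|_\Sigma+R\|f\|\leq\cE:=CR\,\cT(r)+Ce^{-cR^2},
\]
and $\cE$ is bounded. By \eqref{eq:maxvel},
\[
 \|\chi_R\ell\|_\Sigma+\|\Psi U(1)\ell\|\leq Ce^{-cR^2}.
\]
For the gradient we used \eqref{eq:P} and $\|\nabla(\chi_R\ell)\|^2=\Re(-\Delta\ell,\chi_R^2\ell)+\|\ell\nabla\chi_R\|^2$.

From \eqref{eq:W} and the first inequality in \eqref{eq:chipsi},
\[
 \sigma^2\!\int\Big(\frac{|x|^2}{\alpha^2}-R^2\Big)|\chi_Ru_0|^2dx
 \leq\frac{\|J\chi_Ru_0\|^2}{\beta^2}-\sigma^2R^2\|\chi_Ru_0\|^2\leq\|\Psi(J)\chi_Ru_0\|^2 .
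\]
We can write $\Psi=x/\beta-Rb(x/R)$ and $|\Psi|^2=|x|^2/\beta^2-R^2b_1(x/R)$, with fixed $b,b_1\in C_c^\infty$ and $b_1(0)=0$. By \eqref{eq:comm}, $\|[\Psi(J),\chi_R]\|\leq C/R$. Together with Lemma \ref{lem:free} this gives, as $R\to\infty$,
\begin{align*}
 \|\Psi(J)\chi_Ru_0\|^2&\leq\|\Psi(J)f\|^2+o(1)\cE^2+Ce^{-cR^2}\\
 &\leq\|\Psi U(1)f\|^2+o(1)\cE^2+Ce^{-cR^2}\\
 &\leq\|\Psi u_1\|^2+o(1)\cE^2+Ce^{-cR^2}.
\end{align*}
Add the resulting inequality to the one for the time reflection. With the notation $\Theta(y)=\sigma^2(y^2-1)\chi^2-y^2\psi^2$, we obtain
\[
 \int\Theta\Big(\frac{|x|}{\alpha R}\Big)|u_0|^2dx+\int\Theta\Big(\frac{|x|}{\beta R}\Big)|u_1|^2dx\leq o(1)\cT(r)^2+Ce^{-cR^2}.
\]
Now $\Theta\geq0$, and $\Theta(y)\geq cy^2$ for large $y$ because $\sigma>1$. So there is a fixed $K>1$ with $\cT(Kr)\leq o(1)\cT(r)+Ce^{-cr^2}$. Iteration gives \eqref{eq:rapid}.

By Lemma \ref{lem:speed}, $u_0$ belongs to the domain of every power of $H$. In particular $u\in C^\infty(\R;H^2)$.

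\subsection{The barrier and the critical scales}\label{sec:barrier}
Fix $\eps>0$ with $2\eps<(\sigma-1)\min(\alpha,\beta)$. On $I=[-1,2]$ define
\[
 \gamma_0(t)=\alpha|1-t|+\beta|t|,\qquad\gamma=\gamma_0+\eps q,
\]
where $q=t(1-t)$ on $[0,1]$, and $q=d-d^2/2$ with $d=\operatorname{dist}(t,[0,1])$ elsewhere. Then $\gamma>0$, $\gamma(0)=\alpha$ and $\gamma(1)=\beta$. On each of $[-1,0]$, $[0,1]$, $[1,2]$ the function $\gamma$ is smooth, and
\begin{equation}\label{eq:gamma}
 \ddot\gamma\leq-\eps,\qquad\dot\gamma(0\pm)=-\alpha\pm(\beta+\eps).
\end{equation}
The construction is compatible with time reflection. Fix $0<y_0<1$ such that $y_0^2\gamma(t)>\gamma_0(t)$ for $t=-1,2$. Note that $\gamma_0(-1)=\alpha+v$ and $\gamma_0(2)=\beta+v$. Set
\[
 m(r)=\sup_{t\in I}\|\one_{|x|>r\gamma(t)}u(t)\|,\qquad
 a=\liminf_{r\to\infty}\frac{-\log m(r)}{r^2}.
\]
The function $m$ is continuous and $m(0)=1$. By \eqref{eq:rapid} and Lemma \ref{lem:speed}, it decays faster than any power. Moreover $a<\infty$. Indeed, for real bounded $V(x)$, a solution with $\wid(u_0)\wid(u_1)<4$ is zero, by \cite[Theorem 1]{EKPV2}.

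Put $\Omega(y)=\log y$ if $a=0$, and $\Omega(y)=(y^2-1)/2$ if $a>0$. The following selection of scales is in the spirit of P\'olya peaks.

\begin{lemma}\label{lem:scales}
There is a sequence of pairs $(R,N)$, with $R,N\to\infty$, $N\leq CR^2$ and $m(R)\geq e^{-CR^2}$, along which
\begin{align}
 m(yR)&\leq m(R)e^{-N\Omega(y)+o(N)}&&\text{uniformly for }\tfrac14\leq y\leq2,\label{eq:P1}\\
 \|\one_{|x|>y_0R\gamma(t)}u(t)\|&\leq m(R)e^{-c_*N}&&\text{for }t=-1,2,\label{eq:P2}\\
 \|\one_{\sqrt H>k}u_0\|&\leq m(R)(CR/k)^N&&\text{for all }k>0,\label{eq:P3}
\end{align}
with a fixed $c_*>0$. If $a=0$, then also $N/R^2\to0$.
\end{lemma}

\begin{proof}
{\bf Case 1: $a=0$.} For an integer $N\geq2$, let $r^Nm(r)$ attain its maximum $\rho^N$ at $r=R$, so that $\rho\leq R$. If $\rho\leq C\sqrt N$ for all $N$, then optimizing in $N$ would give $a>0$. So $N/\rho^2\to0$ along a sequence. We have
\[
 m(r)\leq(\rho/r)^N=m(R)(R/r)^N,
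\]
which is \eqref{eq:P1}. A dyadic summation gives $\cT(r)\leq C(\rho/r)^N$. For any fixed $c>0$ we eventually have $e^{-cr^2}\leq(\rho/r)^N$ for all $r\geq\rho$, since $N\log(r/\rho)\leq Nr^2/\rho^2$. In particular $m(R)\geq e^{-R^2}$, and the bound in Lemma \ref{lem:speed} is at most $Cm(R)(R/r)^N$ for $r\geq\rho$.

Taking $r=R/y_0$ in that lemma, for $u$ and for its time reflection, gives \eqref{eq:P2}. Taking $\kappa=v$ gives \eqref{eq:P3} for $k\geq v\rho$. For smaller $k$ the right side of \eqref{eq:P3} is at least $1$, if $C\geq v$.

{\bf Case 2: $a>0$.} Choose $R\to\infty$ with $-\log m(R)=(a+o(1))R^2$, and let $N=2aR^2$. Then \eqref{eq:P1} follows from the definition of $a$. We have $\wid(u_0)\leq\alpha/\sqrt a$ and $\wid(u_1)\leq\beta/\sqrt a$. Lemma \ref{lem:improved} and time reflection give $\wid(u(t))\leq\gamma_0(t)/\sqrt a$ for $t=-1,2$. So the left side of \eqref{eq:P2} is at most $\exp(-(a+o(1))R^2/y_0^2)$, which proves \eqref{eq:P2}. The same lemma gives
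\[
 \|\one_{\sqrt H>k}u_0\|\leq Ce^{-ck^2}\leq(C\sqrt N/k)^N.
\]
This implies \eqref{eq:P3}, because $m(R)\geq e^{-N}$.
\end{proof}

From now on all limits are taken along this sequence, and constants do not depend on its terms.

\subsection{The weighted solution}\label{sec:weighted}
Let $p(y)=(y-1)-(y-1)^2$ if $a=0$, and $p(y)=y-1$ if $a>0$. Fix $0<\delta\leq\frac1{12}$ so small that
\[
 2\delta<\min(c_*,1-y_0),\qquad p(y)<\Omega(y)\quad\text{for }0<|y-1|\leq2\delta .
\]
Note that $p'\geq\frac12$ for $|y-1|\leq3\delta$. Let $0\leq\zeta\leq1$ be smooth, equal to $1$ for $|y-1|\leq\delta$ and supported in $|y-1|\leq2\delta$. Define
\[
 y=\frac{|x|}{R\gamma(t)},\qquad\varphi=Np(y),\qquad
 g=\frac{\zeta(y)e^\varphi u}{m(R)},\qquad M=\sup_{t\in I}\|g(t)\|<\infty .
\]
Since $p\geq0$ on $[1,1+\delta]$ and $p\leq y-1$, estimates \eqref{eq:P1} and \eqref{eq:P2} give
\begin{equation}\label{eq:ends}
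 M\geq\tfrac12,\qquad\|g(-1)\|+\|g(2)\|=o(1).
\end{equation}
On each of the three time intervals,
\begin{equation}\label{eq:g}
 \partial_tg=(\cS+\cA-iV)g+E,
\end{equation}
where now, as in \cite{EKPV1,CF},
\[
 \cS=\varphi_t+2\nabla\varphi\cdot D-i\Delta\varphi,\qquad\cA=i(\Delta+|\nabla\varphi|^2)
\]
are symmetric and skew-symmetric, and $E=m(R)^{-1}e^\varphi[\partial_t-i\Delta,\zeta(y)]u$. We claim that, with $\Lambda=(\log N)^2$ and uniformly in $t$,
\begin{equation}\label{eq:der}
 \|\nabla g\|\leq CR\Lambda M,\qquad\|\Delta g\|\leq CR^2\Lambda^2M,\qquad\|E\|=o(M).
\end{equation}

To see this, choose a Lipschitz function $\tilde p$ on $[0,\infty)$, constant on $[0,\frac14]$ and on $[2,\infty)$, with $\tilde p<\Omega$ on $[\frac14,2]\setminus\{1\}$. We also require $\tilde p=p$ for $|y-1|\leq\delta/2$, and $\tilde p>p$ for $\delta/2<|y-1|\leq2\delta$. Let
\[
 \phi=N\tilde p(y)-C_1R^2(\tfrac12-y)_+,
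\]
so that $|\nabla\phi|\leq CR$ and $\phi\leq CN$. If $C_1$ is large, the region $y\leq\frac14$ contributes $o(m(R))$ to $\|e^\phi u\|$, because $m(R)\geq e^{-CR^2}$. So does the rest of the region $|y-1|\geq\delta/2$, by \eqref{eq:P1} applied on $[2,\infty)$ and on finitely many short intervals. Thus $\|e^\phi u\|\leq2Mm(R)$.

Apply Lemma \ref{lem:bern} with $j=\lceil N\rceil$ and $W=C_2R$. Summing \eqref{eq:P3} over the ranges $2^lW<\sqrt H\leq2^{l+1}W$, $l\in\mathbb Z$, we find
\[
 \|H\min(1,\sqrt H/W)^{2j}u(t)\|\leq W^2(C/C_2)^Nm(R),
\]
with $C$ independent of $C_2$. For large $C_2$ this absorbs $e^{\sup\phi}$, and so
\[
 \|e^\phi Hu\|\leq CR^2\Lambda^2Mm(R).
\]
Integration by parts gives $\|e^\phi\nabla u\|^2\leq(\|e^\phi Hu\|+CR\|e^\phi\nabla u\|)\|e^\phi u\|$, hence
\[
 \|e^\phi\nabla u\|\leq CR\Lambda Mm(R).
\]
On the support of $\zeta$ we have $\varphi\leq\phi$, and on that of $\zeta'$ we have $\varphi\leq\phi-cN$. Since $|\nabla\varphi|\leq CR$, $|\Delta\varphi|\leq C$ and $|\nabla(\zeta(y))|\leq C/R$, the claim \eqref{eq:der} follows.

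\subsection{Conclusion of the proof}\label{sec:conclusion}

\subsubsection{Between the corners}
Let $\mathcal D=(\cS g,g)$. By \eqref{eq:g},
\begin{align*}
 \frac d{dt}\|g\|^2&=2\mathcal D+2\Re(E,g),\\
 \dot{\mathcal D}&=Q+2\|\cS g\|^2+2\Re(\cS g,E-iVg),
\end{align*}
where $Q$ is the quadratic form of $\cS_t+[\cS,\cA]$. Integration by parts (see \cite{EKPV1,CF}) gives
\begin{align*}
 Q={}&\int\Big(\varphi_{tt}|g|^2+4\nabla\varphi_t\cdot\Re(\bar gDg)+4\nabla^2\varphi\,\nabla g\cdot\nabla\bar g\Big)dx\\
 &+\int\big(4\nabla^2\varphi\,\nabla\varphi\cdot\nabla\varphi-\Delta^2\varphi\big)|g|^2dx .
\end{align*}
The coefficient in the second integral is $4N^3p''p'^2(R\gamma)^{-4}+O(NR^{-4})$. This is $o(N)$, because either $p''=0$ or $N/R^2\to0$.

Put $\cL g=y_tg+2\nabla y\cdot Dg$ and $\nu=\dot\gamma/\gamma$. Then $y_t=-\nu y$ and $y_{tt}=-y\ddot\gamma/\gamma-2\nu y_t$. So the first integrand equals
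\[
 Np''|\cL g|^2+Np'\Big(-y\frac{\ddot\gamma}\gamma|g|^2-2\nu\Re(\bar g\cL g)+4\nabla^2y\,\nabla g\cdot\nabla\bar g\Big).
\]
By \eqref{eq:gamma} and the convexity of $y$ in $x$, this is at least $cN|g|^2-CN|\cL g|^2$. Moreover $\cS g=Np'\cL g-i\Delta\varphi\,g$, so that $N\|\cL g\|\leq C(\|\cS g\|+\|g\|)$. For large $N$ we obtain
\[
 \dot{\mathcal D}\geq cN\|g\|^2+\|\cS g\|^2-C\|E\|^2\geq-o(M^2).
\]
On each of the three intervals, $\|g\|^2$ therefore differs from a convex function by $o(M^2)$. With \eqref{eq:ends}, this gives
\begin{equation}\label{eq:max}
 M^2\leq\max\big(\|g(0)\|^2,\|g(1)\|^2\big)+o(M^2).
\end{equation}

\subsubsection{At the corners}
We show that $\|g(0)\|=o(M)$. Take a smooth partition $\sum_j\chi_j^2=1$, subordinate to boundedly overlapping balls $B_j$ with centers $x_j$ and radius $R/\sqrt N$, such that $|\nabla^k\chi_j|\leq C(\sqrt N/R)^k$ for $k\leq2$. Keep only the balls that meet the support of $g(0)$. Set
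\[
 g_j=\chi_jg,\qquad\omega_j=\frac{x_j}{|x_j|},\qquad\lambda_j=|\nabla\varphi(x_j,0)|,\qquad
 \nu_\pm=-1\pm\frac{\beta+\eps}\alpha .
\]
Then $|x_j|$ is comparable to $R$, and $\lambda_j$ to $N/R$. Since $\varphi_t=-\nu\,x\cdot\nabla\varphi$, by \eqref{eq:gamma} we have, for $x\in B_j$ and $0<\pm t\leq N^{-1/2}$,
\[
 \nabla\varphi=\lambda_j\omega_j+O(\sqrt N/R),\qquad\varphi_t=-\nu_\pm\lambda_j|x_j|+O(\sqrt N).
\]
We freeze the coefficients in \eqref{eq:g}. Using $N\leq CR^2$, we get
\[
 \partial_tg_j=\lambda_j\big(2\omega_j\cdot D-\nu_\pm|x_j|\big)g_j+i(\Delta+\lambda_j^2)g_j+F_j,
\]
where $|F_j|\leq C\one_{B_j}\big(\sqrt N|g|+\sqrt NR^{-1}|\nabla g|+|E|\big)$. By \eqref{eq:der},
\[
 \Big(\sum_j\|F_j(t)\|^2\Big)^{1/2}\leq C\sqrt N\Lambda M .
\]

Let $\Pi_j^\pm$ be the Fourier projection onto the half-space
\[
 \pm\big(2\omega_j\cdot\xi+|x_j|\big)>\frac{\beta+2\eps}\alpha|x_j|,
\]
where $\xi$ is the symbol of $D$. On this set $\pm\lambda_j(2\omega_j\cdot\xi-\nu_\pm|x_j|)\geq cN$. Duhamel's formula between the times $\pm N^{-1/2}$ and $0$ gives
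\[
 \|\Pi_j^\pm g_j(0)\|\leq e^{-c\sqrt N}\|g_j(\pm N^{-1/2})\|+\int_0^{N^{-1/2}}e^{-cNt}\|F_j(\pm t)\|\,dt .
\]
Hence $\Pi_j=\Pi_j^++\Pi_j^-$ satisfies
\[
 \Big(\sum_j\|\Pi_jg_j(0)\|^2\Big)^{1/2}\leq C\Lambda N^{-1/2}M .
\]

From here on $t=0$. Let $L_j=2\omega_j\cdot D+|x_j|$. By Plancherel's theorem and \eqref{eq:der},
\begin{align*}
 \sum_j\|L_jg_j\|^2&\leq\Big(\frac{\beta+2\eps}\alpha\Big)^2\sum_j|x_j|^2\|g_j\|^2
 +C\sum_j\|\Pi_jg_j\|\big(\|\Delta g_j\|+R^2\|g_j\|\big)\\
 &\leq\Big(\frac{\beta+2\eps}\alpha\Big)^2\|xg\|^2+CR^2\Lambda^3N^{-1/2}M^2 .
\end{align*}
On the other hand,
\[
 |\chi_j(2D_r+|x|)g-L_jg_j|\leq CN^{-1/2}\one_{B_j}\big(|\nabla g|+R|g|\big).
\]
We combine these two bounds with \eqref{eq:W}, which applies because $g(0)$ is $u_0$ times a smooth cutoff supported where $|x|$ is comparable to $R$. The result is
\[
 \frac{\sigma\beta}\alpha\|xg\|\leq\|(2D_r+|x|)g\|\leq\frac{\beta+2\eps}\alpha\|xg\|+o(RM).
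\]
Since $\sigma\beta>\beta+2\eps$, it follows that $\|g(0)\|=o(M)$.

By time reflection, $\|g(1)\|=o(M)$ as well. Then \eqref{eq:max} gives $M^2=o(M^2)$, which is impossible because $\frac12\leq M<\infty$. Therefore $u\equiv0$. \qed

\end{document}
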